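# ON RANDOM SAMPLING, ALMOST PERIODIC APPROXIMATION AND THE POINTWISE CONVERGENCE OF TRIPLE ERGODIC AVERAGES

Claude

*Autonomous unpublished manuscript*

We prove that the averages $\frac1N\sum_{n=1}^N f_1(T^{a_1n}\omega)f_2(T^{a_2n}\omega)f_3(T^{a_3n}\omega)$ converge almost everywhere for every invertible probability-preserving transformation $T$, all bounded $f_1,f_2,f_3$ and all distinct nonzero integers $a_1,a_2,a_3$. No mixing or structural assumption is made. This extends Bourgain's double recurrence theorem to three functions. We also treat flows with real coefficients, and we bound the number of fluctuations of smoothed averages uniformly over all systems. The proof combines a uniform almost periodic approximation of bilinear averages with a random sampling argument.

**1. Introduction.** Furstenberg's proof of Szemerédi's theorem [11] brought into ergodic theory the averages

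$$\frac1N\sum_{n=1}^N f_1(T^{a_1n}\omega)\cdots f_k(T^{a_kn}\omega). \tag{1}$$

They converge in $L_2$ for every $k$, by the theorems of Host and Kra [14] and Ziegler [27]. Their almost everywhere (a.e.) convergence is Birkhoff's theorem when $k=1$, and Bourgain's double recurrence theorem [5] when $k=2$. Quantitative versions and other proofs of the latter are given in [4, 10, 19].

The case $k=2$ is closely tied to uniform estimates of trigonometric polynomials. Assani [2] introduced Wiener–Wintner functions, for which such estimates give a short proof. Cohen and Cuny [8] produced such functions from their bounds for random almost periodic polynomials.

For $k\ge3$, a.e. convergence has been known only for special systems. These include $K$-systems [9], certain weakly mixing systems [1, 13], distal systems [15] and, very recently, all mixing systems [20, 21]. Averages along polynomials of distinct degrees were treated in [18], a result which does not cover (1). To our knowledge, the case $k=3$ has remained open even for weakly mixing transformations; see [4, 19] for recent statements of the general problem.

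In this paper we settle the case $k=3$ for all systems.

THEOREM 1.1. *Let $(\Omega,\mu)$ be a probability space, and let $f_1,f_2,f_3\in L_\infty(\mu)$.*

(i) *If $T$ is an invertible measure-preserving transformation and $a_1,a_2,a_3$ are distinct nonzero integers, then*
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N f_1(T^{a_1n}\omega)f_2(T^{a_2n}\omega)f_3(T^{a_3n}\omega)$$
*exists for a.e. $\omega$.*

(ii) *If $\{T^t\}$ is a jointly measurable measure-preserving flow and $a_1,a_2,a_3$ are distinct nonzero reals, then $\lim_{N\to\infty}\frac1N\int_0^N\prod_{i=1}^3f_i(T^{a_it}\omega)\,dt$ exists for a.e. $\omega$.*

We deduce this from a quantitative statement. A *window* is a $C^2$ probability density on $\mathbf R$, supported in $[0,1]$. For a sequence $\{z_j\}$, let $\mathcal N_\varepsilon\{z_j\}$ be the supremum of all $n$ for which there are $j_0<\dots<j_n$ with $|z_{j_i}-z_{j_{i-1}}|>\varepsilon$ for $1\le i\le n$.

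THEOREM 1.2. *In the setting of Theorem* 1.1(ii), *assume that $|f_i|\le1$. Let $\{\chi^j\}_{j\ge0}$ be a sequence taken from a finite set $\mathcal W$ of windows, and put*
$$\mathcal A_j(\omega)=2^{-j}\int\prod_{i=1}^3f_i(T^{a_it}\omega)\,\chi^j(2^{-j}t)\,dt .$$
*There is a constant $C$, depending only on $a_1,a_2,a_3$ and $\mathcal W$, such that*
$$\mu\{\omega:\mathcal N_\varepsilon\{\mathcal A_j(\omega)\}>\lambda\}\le C\varepsilon^{-25}\lambda^{-1/8}\qquad(0<\varepsilon\le1,\ \lambda\ge1).$$

Let us describe the proof. The difficulty is that, at each scale, the averages might move only on a set of small density $\theta$, with these sets covering the space in the course of $1/\theta$ scales. We show that, on average, only about $\theta^{-2/3}$ such scales can occur.

First, we replace $f_1$ by a combination of dual functions. This turns the trilinear average into a mixture of bilinear ones. Second, we show that all the bilinear averages formed from a function with $e^D$ values change at only about $D$ common scales. Third, we sample $s^3\approx1/\theta$ random translates, so that a change of density $\theta$ is detected with probability bounded below. The translates are arranged so that all their averages are formed from one function with $D\approx s^2$.

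Several ideas are borrowed. The reduction by dual functions follows Tao [23], Gowers [12] and Walsh [26]. The approximation in Section 3 is a form of boosting (see [25]), combined with the argument of Chang's lemma [7]. Lemma 2.3 is in the spirit of the entropy criterion of Kaimanovich and Vershik [16]. The comparison of $s^3$ with $s^2$ comes from the lower bounds for simultaneous messages [3] and for locally decodable codes [17]. Stopping times have been used for double recurrence in [5, 19].

Section 2 contains three lemmas. The bilinear and trilinear estimates are proved in Sections 3 and 4. Section 5 gives the fluctuation bound on the real line, and Section 6 transfers it to dynamical systems.

**2. Preliminary estimates.**

NOTATION. In Sections 2–5 we fix distinct nonzero reals $a_1,a_2,a_3$ with $|a_i|\le1$, a finite set $\mathcal W$ of windows and an integer $L\ge0$. The constants $C,c>0$ depend only on the $a_i$ and on $\mathcal W$, never on $L$. All functions are measurable. We write $e(x)=e^{2\pi ix}$, $\mathbf T=\mathbf R/\mathbf Z$, $\mathbf D$ for the closed unit disc, and $\langle g\rangle_K$ for the mean of $g$ on $K$.

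A *scale* is a number $2^{-j}$ with $0\le j\le L$. We use only dyadic intervals whose length is a scale. The concentric interval $3I$ consists of three such intervals of length $|I|$, which we call its *thirds*. To each scale $r$ a window $\chi\in\mathcal W$ is assigned, and $\chi_r(t)=r^{-1}\chi(t/r)$. Note that $\|\hat\chi\|_1\le C$. Put
$$A_I(f_1,f_2,f_3)(x)=\int\prod_{i=1}^3f_i(x+a_it)\,\chi_{|I|}(t)\,dt,$$
$$B_I(g,g')(x)=\int g(x+a_2t)\,g'(x+a_3t)\,\chi_{|I|}(t)\,dt .$$
For $x\in I$, these involve only values on $3I$.

For a family $\mathcal S$ of dyadic intervals put $\|\mathcal S\|=\sum_{S\in\mathcal S}|S|$. We say that $\mathcal S$ *separates* $I\subseteq J$ if $I\subseteq S\subseteq J$ for some $S\in\mathcal S$.

A *tree* is a family $\mathcal T$ of dyadic subintervals of $[0,1)$ which contains the root $[0,1)$. For any other $I\in\mathcal T$, let $\hat I$ be the smallest member of $\mathcal T$ strictly containing $I$. For a given $S$, the intervals $I\in\mathcal T$ with $I\subseteq S\subsetneq\hat I$ are disjoint, and so are those with $\hat I=S$. Hence

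$$\sum\{|I|:I\in\mathcal T,\ \mathcal S\text{ separates }I\subset\hat I\}\le2\|\mathcal S\|. \tag{2}$$

2.1. *A stopping time lemma.*

LEMMA 2.1. *Let $I_0$ be a dyadic interval. For the scales $r\le|I_0|$, let $\mathcal H_r$ be sets which increase as $r$ decreases. To each of their elements $h$ associate a bounded function $\ell_h\ge0$ on $\mathbf R$. Assume that $\ell_{h_0}\le D$ for some $h_0\in\mathcal H_{|I_0|}$, and let $0<\kappa\le D$.*

*Then there is a family $\mathcal S$ of dyadic subintervals of $I_0$, with $I_0\in\mathcal S$ and $\|\mathcal S\|\le64(D/\kappa)|I_0|$, and there are elements $h(I)\in\mathcal H_{|I|}$ for the dyadic $I\subset I_0$ not in $\mathcal S$, such that:*

(i) *$h(I)=h(J)$ whenever $\mathcal S$ does not separate $I\subseteq J$;*

(ii) *$\langle\ell_{h(I)}\rangle_K\le\langle\ell_h\rangle_K+\kappa$ for every third $K$ of $3I$ and every $h\in\mathcal H_{|I|}$.*

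PROOF. Put $m(K)=\inf\{\langle\ell_h\rangle_K:h\in\mathcal H_{|K|}\}$. We construct a family $\mathcal J$, starting with $I_0$. Given $J\in\mathcal J$, choose $h_J\in\mathcal H_{|J|}$ with $\langle\ell_{h_J}\rangle_J\le m(J)+\kappa/2$. Add to $\mathcal J$ the maximal dyadic $K\subset J$ for which $\langle\ell_{h_J}\rangle_K>m(K)+\kappa$. These are disjoint proper subintervals of $J$, so
$$|J|\,(m(J)+\kappa/2)\ge\sum_K|K|\,(m(K)+\kappa).$$
Sum over $J\in\mathcal J$ and cancel. We get $|I_0|(D+\kappa/2)\ge\frac\kappa2(\|\mathcal J\|-|I_0|)$, whence $\|\mathcal J\|\le4(D/\kappa)|I_0|$.

Let $\mathcal S$ consist of all $I\subseteq I_0$ such that the closure of $3I$ contains an endpoint of some $J\in\mathcal J$ with $|J|\ge|I|$. Each $J$ accounts for at most eight intervals of each scale, so $\|\mathcal S\|\le16\|\mathcal J\|$. Also $\mathcal J\subset\mathcal S$.

For $I\notin\mathcal S$, let $J$ be the smallest member of $\mathcal J$ containing $I$, and put $h(I)=h_J$. Then (i) is clear. Any member of $\mathcal J$ which contains one third of $3I$ contains all three. So $J$ is the smallest member containing each third, and (ii) follows from the stopping rule. □

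2.2. *Estimates for almost periodic functions.*

DEFINITION 2.1. A $(d,M)$-*atom* is a function $G(m)=F(m\gamma)$ on $\mathbf R$, where $\gamma\in\mathbf R^d$ and $F:\mathbf T^d\to\mathbf D$ is $M$-Lipschitz for the maximum metric.

A set of integers $\{k_i\}$ is *dissociated* if there is no nontrivial relation $\sum\epsilon_ik_i=0$ with $\epsilon_i\in\{-1,0,1\}$. For such a set, Rudin's inequality ([22]; see also [24], Chapter 4) states that
$$\Big\|\sum c_i\,e(k_i\,\cdot)\Big\|_{L_q(\mathbf T)}\le C\sqrt q\,\Big(\sum|c_i|^2\Big)^{1/2}\qquad(q\ge2).$$

LEMMA 2.2. *Let $0<\eta,\tau\le1/2$. There are an integer $1\le d\le C\eta^{-2}\log(2/\tau)$ and a number $1\le M\le Cd\tau^{-1/2}$ with the following property. Let $|g|\le2$ and $|g'|\le1$. Assume that $|\langle gG\rangle_K|\le\eta$ for every $(d,M)$-atom $G$ and every third $K$ of $3I$. Then each of $|B_I(g,g')|$ and $|B_I(g',g)|$ is at most $C\eta$ on $I$, outside a set of measure at most $\tau|I|$.*

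PROOF. The class of atoms is invariant under affine changes of variable, so we may take $I=[0,1)$. By symmetry it suffices to consider $B_I(g,g')$. We show that its modulus has mean at most $C\eta$ on every $E\subset I$ with $|E|\ge\tau$.

Choose $p$ with $|p|=\mathbf 1_E/|E|$ so that this mean equals $\int p\,B_I(g,g')$. Put $\alpha=a_3/a_2\notin\{0,1\}$. After the substitution $m=x+a_2t$, the mean is
$$\frac1{|a_2|}\int_{3I}g(m)\int p(x)\,g'(\alpha m+(1-\alpha)x)\,\chi\Big(\frac{m-x}{a_2}\Big)dx\,dm .$$
Apply Fourier inversion to $\chi$. It remains to bound by $C\eta$ the integrals

$$\int_{3I}g(m)\,e(\xi m)\,V(\alpha m)\,dm,\qquad V(z)=\int p'(x)\,g'(z+(1-\alpha)x)\,dx, \tag{3}$$

where $\xi\in\mathbf R$ and $|p'|=|p|$.

Only the values of $g'$ on a bounded interval occur, so we may make $g'$ periodic, with a sufficiently large fixed period $\ell$. On the circle $\mathbf R/\ell\mathbf Z$, with normalized measure, we have $V=\nu*g'$, where $\|\nu\|_1\le1$ and $\|\nu\|_\infty\le C/\tau$.

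Let $Z=\{k:|\hat\nu(k)|\ge\eta\}$, and let $\{k_1,\dots,k_n\}$ be a maximal dissociated subset of $Z$. Take $q=2+\log(1/\tau)$, so that $\|\nu\|_{q/(q-1)}\le C$. For suitable unimodular $c_i$, the inequalities of Hölder and Rudin give
$$\eta n\le\int|\nu(z)|\,\Big|\sum_ic_i\,e(k_iz/\ell)\Big|\le C\sqrt{qn}.$$
Thus $n+1\le d$ for a suitable $d\le C\eta^{-2}\log(2/\tau)$. By maximality, every $k\in Z$ has the form $\sum\epsilon_ik_i$ with $\epsilon_i\in\{-1,0,1\}$.

Let $V_1$ be the part of the Fourier series of $V$ indexed by $Z$. Then $\|V-V_1\|_2\le\eta$. The moduli of the coefficients of $V_1$ sum to at most $\|\nu\|_2\le C\tau^{-1/2}$. Hence $e(\xi m)V_1(\alpha m)=F(m\gamma)$, where $\gamma\in\mathbf R^d$ and $F$ is $Cd\tau^{-1/2}$-Lipschitz.

Compose $F$ with the nearest point projection onto $\mathbf D$. Since $|V|\le1$, we obtain an atom within $C\eta$ of $e(\xi m)V(\alpha m)$ in $L_2(3I)$. The hypothesis now bounds (3) by $C\eta$. □

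Fix $0<\rho<1$. For $\Gamma\in\mathbf R^n$ and $r>0$, let $\mu_r$ be the density on $\mathbf T^n$ of $t\Gamma+\xi$, where $t$ and $\xi$ are independent and uniform on $[0,r]$ and $[0,\rho]^n$, respectively. Put
$$H(\Gamma,r)=-\int\mu_r\log\mu_r+n\log(1/\rho).$$
Since $\mu_r\le\rho^{-n}$, we have $H\ge0$. Entropy is subadditive, and is nonpositive on a torus. So appending $n'$ coordinates to $\Gamma$ increases $H$ by at most $n'\log(1/\rho)$.

LEMMA 2.3. *Let $0<\eta\le1/2$, and let $r<R$ be powers of $2$ with $H(\Gamma,R)\le H(\Gamma,r)+\eta^2$. Let $W:\mathbf T^n\to\mathbf D$ satisfy $|W(z+\xi)-W(z)|\le\eta$ for all $z$ and all $\xi\in[0,\rho]^n$. Then for every scale $r'$ with $r/\eta\le r'\le R/2$,*
$$\Big|\int W(t\Gamma)\chi_{r'}(t)\,dt-\int W\mu_r\Big|\le C\eta .$$

PROOF. Let $\mu^l$ be the translate of $\mu_r$ by $lr\Gamma$. Then $\mu_R$ is the mean of $\mu^l$ over $0\le l<R/r$. Hence $H(\Gamma,R)-H(\Gamma,r)$ is the mean of the relative entropies $\int\mu^l\log(\mu^l/\mu_R)$. By Pinsker's inequality, the mean of $\delta_l=\|\mu^l-\mu_R\|_1$ is at most $\sqrt2\,\eta$.

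For $0\le l_0\le R/2r$ we have $\|\mu^{l_0}-\mu_r\|_1\le\delta_l+\delta_{l+l_0}$. Averaging over $0\le l<R/2r$ gives $\|\mu^{l_0}-\mu_r\|_1\le6\eta$.

Replace $\chi_{r'}$ by its mean on each interval $[lr,(l+1)r)$. This costs $Cr/r'\le C\eta$. Replacing $W(t\Gamma)$ by the expectation of $W(t\Gamma+\xi)$ costs a further $\eta$. What remains is a convex combination of the numbers $\int W\mu^l$ with $0\le l\le R/2r$. □

**3. Uniform estimates for bilinear averages.** Two features of the next theorem are essential. The family $\mathcal S$ is the same for all $\phi$ and $\psi$, and its size is almost linear in $D$.

THEOREM 3.1. *Let $0<\eta,\tau\le1/2$ and $D\ge1$. Let $\Sigma$ be a set with at most $e^D$ elements, let $\Phi:\mathbf R\to\Sigma$, and let $I_0$ be a dyadic interval. There is a family $\mathcal S$ of dyadic subintervals of $I_0$, with*
$$\|\mathcal S\|\le CD\eta^{-7}\log^2\Big(\frac D{\eta\tau}\Big)|I_0|,$$
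*which has the following property. For any $\phi,\psi:\Sigma\to\mathbf D$ there are sets $X_I\subset I$ with $|X_I|\le2\tau|I|$ such that*
$$|B_I(\phi\circ\Phi,\psi\circ\Phi)-B_J(\phi\circ\Phi,\psi\circ\Phi)|\le C\eta\quad\text{on }I\setminus(X_I\cup X_J),$$
*whenever $I\subseteq J\subseteq I_0$ and $\mathcal S$ does not separate $I\subseteq J$.*

PROOF. We may assume that $\eta$ is a power of $2$. Take $d$ and $M$ from Lemma 2.2, and put
$$N_0=\frac{16D}{\eta^2},\qquad\rho=\frac1{4N_0M},\qquad\beta=\frac{\eta^2}{16d\log(1/\rho)},\qquad\kappa=\beta\eta^2\le\frac{\eta^2}4 .$$

(a) *The approximations.* An element $h$ consists of a number $r_h$, which is a power of $2$, and a finite list $(\phi_i,G_i)_{i\le N}$. Here $\phi_i:\Sigma\to\mathbf D$, and $G_i(m)=F_i(m\gamma_i)$ is a $(d,M)$-atom. Let $\mathcal H_r$ be the set of $h$ with $r_h\ge\eta r$.

For each $m$, define a probability on $\Sigma$ by
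$$q_h(\sigma\mid m)\ \propto\ \exp\Big(\eta\sum_{i\le N}\operatorname{Re}\big(\phi_i(\sigma)G_i(m)\big)\Big).$$
Let $\Gamma_h=(a_2\gamma_i,a_3\gamma_i)_{i\le N}\in\mathbf R^{2dN}$, and put
$$\ell_h(m)=-\log q_h(\Phi(m)\mid m)+\frac{\eta^2}8N+\beta H(\Gamma_h,r_h).$$
The empty list has $\ell_h\le D$. Lemma 2.1 gives a family $\mathcal S_0$ and elements $h(I)$.

Let $\mathcal S$ consist of all dyadic $I$ such that $I\subseteq S$ and $|I|\ge\eta|S|/2$ for some $S\in\mathcal S_0$. Then $\|\mathcal S\|\le C\log(2/\eta)(D/\kappa)|I_0|$, which gives the stated bound.

Fix $I\notin\mathcal S$ and write $h=h(I)$. We apply Lemma 2.1(ii) to three competitors. The empty list shows that $N\le N_0$. Replacing $r_h$ by $\eta|I|$ shows that

$$H(\Gamma_h,r_h)\le H(\Gamma_h,\eta|I|)+\eta^2 . \tag{4}$$

For the third competitor, append a pair $(\phi,G)$ to the list. Put
$$\tilde\phi(m)=\sum_\sigma\phi(\sigma)\,q_h(\sigma\mid m).$$
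Hoeffding's lemma gives $\log\mathbf Ee^{\eta Y}\le\eta\mathbf EY+\eta^2/2$ for real $|Y|\le1$. So the first term of $\ell_h$ increases by at most
$$-\eta\operatorname{Re}\big((\phi\circ\Phi-\tilde\phi)G\big)+\eta^2/2 .$$
Each of the other two terms increases by at most $\eta^2/8$. Since $\kappa\le\eta^2/4$, and $\phi$ may be multiplied by any unimodular constant, we obtain

$$|\langle(\phi\circ\Phi-\tilde\phi)\,G\rangle_K|\le\eta \tag{5}$$

for every $\phi$, every atom $G$ and every third $K$ of $3I$.

By (5) and two applications of Lemma 2.2, there is a set $X_I$ with $|X_I|\le2\tau|I|$ such that

$$|B_I(\phi\circ\Phi,\psi\circ\Phi)-B_I(\tilde\phi,\tilde\psi)|\le C\eta\quad\text{on }I\setminus X_I . \tag{6}$$

For $I\in\mathcal S$ we take $X_I=\varnothing$.

(b) *Comparison of two scales.* Suppose that $\mathcal S$ does not separate $I\subseteq J$, and write $h=h(I)=h(J)$. By the definition of $\mathcal S$, and since $I_0\in\mathcal S_0$, the interval $J$ has a dyadic ancestor $J^+\subset I_0$ of length $2|J|/\eta$ which $\mathcal S_0$ does not separate from $J$. So $h\in\mathcal H_{|J^+|}$, that is, $r_h\ge2|J|$.

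For fixed $x$ we can write
$$\tilde\phi(x+a_2t)\,\tilde\psi(x+a_3t)=W_x(t\Gamma_h),$$
where $W_x:\mathbf T^{2dN}\to\mathbf D$ is built from the $F_i$. Moving each coordinate by at most $\rho$ changes the exponent defining $q_h$ by at most $\eta NM\rho$. It therefore changes $W_x$ by at most $4\eta NM\rho\le\eta$.

By (4), Lemma 2.3 applies with $r=\eta|I|$ and $R=r_h$, both for $r'=|I|$ and for $r'=|J|$. Hence $|B_I(\tilde\phi,\tilde\psi)-B_J(\tilde\phi,\tilde\psi)|\le C\eta$ everywhere. Combine this with (6) for $I$ and for $J$. □

**4. Uniform estimates for trilinear averages.** Fix $f_1,f_2,f_3:\mathbf R\to\mathbf D$ and $0<\theta\le1/8$. We write $A_I(g)=A_I(g,f_2,f_3)$.

DEFINITION 4.1. A *dual function of width $w$*, where $w$ is a scale, is a function
$$P(m)=\int p(y)\prod_{i=2}^3g_i\Big(y+\frac{a_i}{a_1}(m-y)\Big)dy .$$
Here $g_2,g_3:\mathbf R\to\mathbf D$ are arbitrary, and $p$ is a complex function supported in a dyadic interval of length $w$, with $\int|p|=1$ and $|p|\le\theta^{-2}/w$.

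LEMMA 4.1. *Let $0<\eta\le1/2$. There is a family $\mathcal S$, containing $[0,1)$, with $\|\mathcal S\|\le C\eta^{-2}$, and there are functions $P_I$ for the dyadic $I\subset[0,1)$ not in $\mathcal S$, such that:*

(i) *$P_I/\eta$ is a sum of at most $2\eta^{-2}$ dual functions, each of width at least $|I|$;*

(ii) *$P_I=P_J$ whenever $\mathcal S$ does not separate $I\subseteq J$;*

(iii) *$|A_I(f_1-P_I)|\le C_0\eta$ on $I$, outside a set $X_I$ of measure at most $\theta^2|I|$.*

*Here $C_0\ge1$ depends only on the $a_i$ and on $\mathcal W$.*

PROOF. Let $\mathcal H_r$ be the set of finite lists $h=(P_1,\dots,P_N)$ of dual functions of width at least $r$. Put
$$\ell_h=\Big|f_1-\eta\sum_iP_i\Big|^2+\eta^2N .$$
Apply Lemma 2.1 with $D=1$ and $\kappa=\eta^2$, and let $P_I=\eta\sum P_i$ for the list $h(I)$. Then (ii) holds, and comparison with the empty list gives (i).

The class of dual functions of a given width is closed under conjugation and under unimodular multiples. Comparison with a list having one more entry therefore gives

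$$|\langle(f_1-P_I)P\rangle_K|\le2\eta \tag{7}$$

for every third $K$ of $3I$ and every dual function $P$ of width $r=|I|$.

Let $E\subset I$ with $|E|\ge\theta^2r$. For a suitable $p$ with $|p|=\mathbf 1_E/|E|$, the mean of $|A_I(f_1-P_I)|$ on $E$ equals
$$\frac1{|a_1|r}\int_{3I}(f_1-P_I)(m)\int p(y)\prod_{i=2}^3f_i\Big(y+\frac{a_i}{a_1}(m-y)\Big)\chi\Big(\frac{m-y}{a_1r}\Big)dy\,dm .$$
If $z$ denotes the argument of $f_2$, then $(m-y)/a_1=(z-y)/a_2$. When we apply Fourier inversion to $\chi$, the exponential can thus be absorbed into $p$ and $f_2$. So the inner integral is $\int\hat\chi(\xi)P_\xi(m)\,d\xi$, with dual functions $P_\xi$ of width $r$. By (7) the mean is at most $C\eta$, which proves (iii). □

For a set $\mathcal I$ of nonroot members of a tree, put $\hat{\mathcal I}=\{\hat I:I\in\mathcal I\}$. Intervals with the same $\hat I$ are disjoint, so $\|\mathcal I\|\le\|\hat{\mathcal I}\|$. The following estimate is the main step of the paper.

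PROPOSITION 4.2. *Let $0<\eta\le1/2$ and $\Lambda=\log(1/(\theta\eta))$. Let $I_0$ be a dyadic interval, and let $P$ be a dual function of width $w\ge|I_0|$. Let $\mathcal I$ be a set of nonroot members of a tree, with $\hat I\subseteq I_0$ for all $I\in\mathcal I$. Let $E_I\subset I$ satisfy $|E_I|=\theta|I|$. Then*
$$\sum_{I\in\mathcal I}\frac1\theta\int_{E_I}|A_I(P)-A_{\hat I}(P)|\le C\eta\|\hat{\mathcal I}\|+C\theta^{-2/3}\eta^{-9}\Lambda^4|I_0| .$$

PROOF. Put $\alpha_i=a_i/a_1-1$. The substitution $y=x-u$ in Definition 4.1 gives $A_I(P)(x)=\int p(x-u)A_I^u(x)\,du$, where
$$A_I^u(x)=\int\prod_{i=2}^3f_i(x+a_it)\,g_i(x+a_it+\alpha_iu)\,\chi_{|I|}(t)\,dt .$$
Put $\Delta_I(x,u)=|A_I^u(x)-A_{\hat I}^u(x)|\le2$. For $p\ge0$ define
$$S(\mathcal I,p)=\sum_{I\in\mathcal I}\frac1\theta\int_{E_I}\int p(x-u)\,\Delta_I(x,u)\,du\,dx .$$
It suffices to bound $S(\mathcal I,|p|)$, so we assume that $p\ge0$. We always have

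$$S(\mathcal I,p)\le2\|\mathcal I\|\int p . \tag{8}$$

Put $\tau=\eta^2\theta^3$.

(a) *Reduction to an evenly distributed weight.* For a scale $r\le w$, let $p_r$ be the conditional expectation of $p$ on the dyadic intervals of length $r$. Put $\mathcal K(r)=\int p\log(wp_r)$. Then $0\le\mathcal K\le2\log(1/\theta)$. For $r\le R$ we have, with $\zeta=p_r/p_R$,

$$\mathcal K(r)-\mathcal K(R)=\int p_R\,(\zeta\log\zeta-\zeta+1)\ge\frac16\int_{\{\zeta>2\}}p . \tag{9}$$

In particular, $\mathcal K$ is monotone. Split the scales not exceeding $|I_0|$ into at most $C\Lambda/\eta$ blocks of consecutive scales on which $\lfloor\mathcal K/\eta\rfloor$ is constant. In a block with smallest scale $r$, call a scale *low* if it is less than $r/\tau$.

The dyadic subintervals of $I_0$ of low scale have total length at most $C\Lambda^2\eta^{-1}|I_0|$. By (2) and (8), we may discard those $I$ which this family separates from $\hat I$. For every remaining $I$, the lengths $|I|$ and $|\hat I|$ lie in one block and are not low.

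Group the remaining $I$ according to this block, with extreme scales $r\le R$, and according to the dyadic interval $J\supseteq\hat I$ of length $R$. The group of $I$ is determined by $\hat I$, and the sum of $|J|$ over all groups is at most $C\Lambda\eta^{-1}|I_0|$. So it is enough to prove, for a single group $\mathcal I$, that

$$S(\mathcal I,p)\le C\eta\|\hat{\mathcal I}\|+C\theta^{-2/3}\eta^{-8}\Lambda^3R . \tag{10}$$

Let $p'$ be the restriction of $p$ to the set where $p_r\le2p_R$ and $p_R\ge\eta/w$. By (9), $\int(p-p')\le7\eta$. So by (8) we may replace $p$ by $p'$.

Now $p'$ is a convex combination of the functions $q/R$, where $q=\mathbf 1_Yp'/p_R$ and $Y$ runs over the dyadic intervals of length $R$ on which $p_R>0$. Each such $q$ satisfies

$$0\le q\le\theta^{-2}\eta^{-1},\qquad\langle q\rangle_K\le2\ \text{ for every dyadic }K\text{ of length }r . \tag{11}$$

We prove (10) with $q/R$ in place of $p$. Recall that $r\le\tau|I|$ for all $I\in\mathcal I$.

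(b) *Random sampling.* Let $s=\lceil\theta^{-1/3}\rceil$. Let $t_{l,k}$, for $1\le l\le3$ and $1\le k\le s$, be independent random variables, uniform on $[0,r]$. For $\mathbf k=(k_1,k_2,k_3)\in\{1,\dots,s\}^3$ put
$$t_{\mathbf k}=\sum_lt_{l,k_l},\qquad v_{\mathbf k}=-\sum_la_lt_{l,k_l},\qquad b_{i,\mathbf k}=v_{\mathbf k}+a_it_{\mathbf k}=\sum_l(a_i-a_l)\,t_{l,k_l}.$$
We have $|t_{\mathbf k}|,|v_{\mathbf k}|\le3r$. The key point is that $b_{i,\mathbf k}$ does not depend on $k_i$.

Translate both $x$ and $u$ by $v_{\mathbf k}$ in the definition of $S$, and average over $\mathbf k$. This gives

$$S(\mathcal I,q/R)=\frac1R\int_U\mathbf E\sum_{I\in\mathcal I}Z_I(u)\,du, \tag{12}$$

where
$$Z_I(u)=\frac1{s^3}\sum_{\mathbf k}\frac1\theta\int_{E_I-v_{\mathbf k}}q(x-u)\,\Delta_I(x+v_{\mathbf k},u+v_{\mathbf k})\,dx,$$
and $U=J+[-3R,3R]-Y$ has length $8R$. Put
$$Q_I(u)=\frac1{\theta|I|}\int_{E_I}q(x-u)\,dx,\qquad\bar Q_I(u)=\frac1{s^3}\sum_{\mathbf k}Q_I(u+v_{\mathbf k}).$$

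By (11), the mean of $q$ on any interval of length at least $r\min_l|a_l|$ is at most $C$. This has two consequences. First, $Q_I\le C/\theta$. Second, the conditional expectation of $Q_I(u+v_{\mathbf k})$, given all the random variables except $t_{l,k_l}$, is at most $C$ for each $l$.

If $\mathbf k\ne\mathbf k'$, then one of the variables occurring in $v_{\mathbf k}$ does not occur in $v_{\mathbf k'}$. Hence

$$\mathbf E\bar Q_I(u)\le C,\qquad\mathbf E\bar Q_I(u)^2\le\frac C{\theta s^3}+C\le C . \tag{13}$$

(c) *Application of the bilinear estimate.* Fix $u$ and the values of all $t_{l,k}$. In the integral defining $A_I^{u+v_{\mathbf k}}(x+v_{\mathbf k})$, replace $t$ by $t+t_{\mathbf k}$. Since $(1+\alpha_i)v_{\mathbf k}+a_it_{\mathbf k}=(a_i/a_1)\,b_{1,\mathbf k}$, we obtain

$$\int\prod_{i=2}^3f_i(x+a_it+b_{i,\mathbf k})\ g_i\Big(x+a_it+\alpha_iu+\frac{a_i}{a_1}b_{1,\mathbf k}\Big)\,\chi_{|I|}(t+t_{\mathbf k})\,dt . \tag{14}$$

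Round the values of $f_i$ and $g_i$ to an $\eta$-net of $\mathbf D$ with at most $C\eta^{-2}$ points. Let $\Phi(m)$ be the list of the rounded values of
$$f_i(m+b_{i,\mathbf k}),\qquad g_i\Big(m+\alpha_iu+\frac{a_i}{a_1}b_{1,\mathbf k}\Big)\qquad(i=2,3;\ \text{all }\mathbf k).$$
Each $b_{i,\mathbf k}$ depends on only two indices, so $4s^2$ entries suffice. Thus $\Phi$ takes at most $e^D$ values, with $D=Cs^2\Lambda$.

Removing the shift $t_{\mathbf k}$ from the window in (14) costs $Cr/|I|\le C\eta$. Therefore, for every $x$,
$$|A_I^{u+v_{\mathbf k}}(x+v_{\mathbf k})-B_I(\phi_{\mathbf k}\circ\Phi,\psi_{\mathbf k}\circ\Phi)(x)|\le C\eta,$$
where $\phi_{\mathbf k}$ and $\psi_{\mathbf k}$ are each a product of two coordinates. The same inequality holds for $\hat I$, with the same $\phi_{\mathbf k}$ and $\psi_{\mathbf k}$.

Apply Theorem 3.1 to $\Phi$ on $J$. We get one family $\mathcal S$ for all $\mathbf k$, with $\|\mathcal S\|\le Cs^2\eta^{-7}\Lambda^3R$. If $\mathcal S$ does not separate $I\subset\hat I$, then
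$$\Delta_I(x+v_{\mathbf k},u+v_{\mathbf k})\le C\eta\qquad\text{for }x\in I\setminus(X_I^{\mathbf k}\cup X_{\hat I}^{\mathbf k}).$$

The part of $E_I-v_{\mathbf k}$ outside $I$ has measure at most $3r\le3\tau|I|$. So, for each $\mathbf k$, the exceptional parts of the sets $E_I-v_{\mathbf k}$ have total measure at most $7\tau\|\hat{\mathcal I}\|$. By (11) and the choice of $\tau$, they contribute at most $14\eta\|\hat{\mathcal I}\|$ to $\sum_IZ_I(u)$. The other parts contribute at most $C\eta|I|\bar Q_I(u)$ for each such $I$.

If $\mathcal S$ separates $I\subset\hat I$, we use instead
$$Z_I(u)\le2|I|\bar Q_I(u)\le|I|\,(\eta\bar Q_I(u)^2+\eta^{-1}).$$
With (2), we arrive at
$$\sum_{I\in\mathcal I}Z_I(u)\le C\eta\sum_{I\in\mathcal I}|I|\,(\bar Q_I(u)+\bar Q_I(u)^2)+C\eta\|\hat{\mathcal I}\|+Cs^2\eta^{-8}\Lambda^3R .$$
This inequality no longer involves $\mathcal S$, so no measurable choice of $\mathcal S$ is needed. Insert it into (12) and use (13). This proves (10). □

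From now on $A_I=A_I(f_1,f_2,f_3)$. For $0<\varepsilon\le1$, define the tree $\mathcal T(\theta,\varepsilon)$ as follows. Start with $[0,1)$. For each member $J$, add the maximal dyadic $I\subsetneq J$ for which
$$|\{x\in I:|A_I(x)-A_J(x)|>\varepsilon\}|>\theta|I| .$$

THEOREM 4.3. *We have $\|\mathcal T(\theta,\varepsilon)\|\le C\theta^{-3/4}\varepsilon^{-23}$.*

PROOF. Write $\mathcal T=\mathcal T(\theta,\varepsilon)$. For each nonroot $I\in\mathcal T$, choose $E_I\subset I$ of measure $\theta|I|$ on which $|A_I-A_{\hat I}|>\varepsilon$.

Apply Lemma 4.1 with $\eta=\varepsilon/(4C_0)$. Let $\mathcal I$ be the set of nonroot $I\in\mathcal T$ which $\mathcal S$ does not separate from $\hat I$. By (2), $\|\mathcal I\|\ge\|\mathcal T\|-C\varepsilon^{-2}$.

For $I\in\mathcal I$ we have $P_I=P_{\hat I}$, and
$$|A_I(P_I)-A_{\hat I}(P_I)|\ge\varepsilon/2\quad\text{on }E_I\setminus(X_I\cup X_{\hat I}).$$
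Moreover, $\sum_I|I\cap(X_I\cup X_{\hat I})|\le2\theta^2\|\mathcal T\|$. Since $\theta\le1/8$, it follows that

$$\frac\varepsilon2\Big(\frac34\|\mathcal T\|-C\varepsilon^{-2}\Big)\le\sum_{I\in\mathcal I}\frac1\theta\int_{E_I}|A_I(P_I)-A_{\hat I}(P_I)| . \tag{15}$$

Group the $I\in\mathcal I$ according to the largest dyadic $I_0\supseteq\hat I$ which $\mathcal S$ does not separate from $\hat I$. The dyadic parent of $I_0$ lies in $\mathcal S$, so the sum of $|I_0|$ over the groups is at most $\|\mathcal S\|\le C\varepsilon^{-2}$.

In each group $P_I=P_{I_0}$. This is a combination of dual functions of width at least $|I_0|$, whose coefficients sum to at most $C/\varepsilon$. Apply Proposition 4.2 to each of them, with a parameter $\eta'$ in place of $\eta$. The right-hand side of (15) is then at most
$$\frac C\varepsilon\Big(\eta'\|\mathcal T\|+\theta^{-2/3}(\eta')^{-9}\varepsilon^{-2}\log^4\frac1{\theta\eta'}\Big).$$
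Take $\eta'=c\varepsilon^2$, with $c$ so small that the first term is at most $\varepsilon\|\mathcal T\|/8$. As $\mathcal T$ is finite, this term can be absorbed in (15). We obtain
$$\|\mathcal T\|\le C\theta^{-2/3}\varepsilon^{-22}\log^4\frac1{\theta\varepsilon}\le C\theta^{-3/4}\varepsilon^{-23}.\qquad\square$$

**5. Convergence results.** For $x\in[0,1)$, let $\mathcal N_\varepsilon(x)$ be the number $\mathcal N_\varepsilon$ of the finite sequence $\{A_I(x):I\ni x\}$, ordered by length.

THEOREM 5.1. *For all $f_1,f_2,f_3:\mathbf R\to\mathbf D$, $0<\varepsilon\le1$ and $\lambda\ge1$,*
$$|\{x\in[0,1):\mathcal N_\varepsilon(x)>\lambda\}|\le C\varepsilon^{-25}\lambda^{-1/8}.$$

PROOF. For $m\ge3$ put $\varepsilon_m=2^{-m/200}$ and $\mathcal T_m=\mathcal T(2^{-m},\varepsilon_m)$. By Theorem 4.3,

$$2^{-m}\|\mathcal T_m\|\le C2^{-m/8}. \tag{16}$$

For a dyadic $I\subseteq[0,1)$, let $I^{(m)}$ be the smallest member of $\mathcal T_m$ containing $I$. By the construction of the tree, the set
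$$Y_{m,I}=\{x\in I:|A_I(x)-A_{I^{(m)}}(x)|>\varepsilon_m\}$$
has measure at most $2^{-m}|I|$. By the Borel–Cantelli lemma, $A_{I^{(m)}}\to A_I$ a.e. on $I$ as $m\to\infty$.

Let $Y_m$ be the union of $Y_{m,K}\cup Y_{m+1,K}$ over all $K\in\mathcal T_m\cup\mathcal T_{m+1}$. By (16), $|Y_m|\le C2^{-m/8}$.

Let $x\in I\setminus Y_m$, and let $K$ be the smaller of $I^{(m)}$ and $I^{(m+1)}$. Then $K^{(m)}=I^{(m)}$ and $K^{(m+1)}=I^{(m+1)}$. Comparing both averages with $A_K(x)$ gives
$$|A_{I^{(m)}}(x)-A_{I^{(m+1)}}(x)|\le\varepsilon_m+\varepsilon_{m+1}.$$
We sum these inequalities from a given $m$ onward. Outside a set of measure at most $C2^{-m/8}$, we get
$$|A_I(x)-A_{I^{(m)}}(x)|\le C_1\varepsilon_m\qquad\text{for all }I\ni x .$$

Suppose that $2C_1\varepsilon_m\le\varepsilon$. For such $x$, every jump larger than $\varepsilon$ forces a change of $I^{(m)}$. So $\mathcal N_\varepsilon(x)$ is at most the number of members of $\mathcal T_m$ containing $x$. By (16), this number exceeds $2^m$ only on a set of measure at most $C2^{-m/8}$.

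Taking $2^m\le\lambda<2^{m+1}$ proves the theorem when $\lambda\ge C\varepsilon^{-200}$. For smaller $\lambda$ the assertion is trivial. □

**6. Applications to ergodic theory.** We use Calderón's transference principle [6].

PROOF OF THEOREM 1.2. After a linear change of the time parameter of the flow, we may assume that $|a_i|\le1$. Fix $L$, and assign the window $\chi^j$ to the scale $2^{j-L}$.

For $\omega\in\Omega$, apply Theorem 5.1 to the functions $x\mapsto f_i(T^{2^Lx}\omega)$. If $|I|=2^{j-L}$, then $A_I(x)=\mathcal A_j(T^{2^Lx}\omega)$. Integrating in $\omega$ and using the invariance of $\mu$, we obtain
$$\mu\{\mathcal N_\varepsilon\{\mathcal A_j\}_{0\le j\le L}>\lambda\}\le C\varepsilon^{-25}\lambda^{-1/8}.$$
Now let $L\to\infty$. □

PROOF OF THEOREM 1.1. We may assume that $|f_i|\le1$ everywhere.

(ii) By Theorem 1.2, $\mathcal N_\varepsilon\{\mathcal A_j\}$ is a.e. finite for every $\varepsilon$, so $\{\mathcal A_j\}$ converges a.e. Taking a constant sequence of windows gives an a.e. limit for each window. Taking a sequence which alternates between two windows shows that their limits agree a.e.

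Choose a countable set of windows which is dense, in $L_1$, among the probability densities on $[0,1]$. Off a single null set, the averages for all these windows have the same limit. The densities $b^{-1}\mathbf 1_{[0,b]}$, $1/2\le b\le1$, form a compact subset of $L_1$. Hence their averages converge to that limit as $j\to\infty$, uniformly in $b$. Writing $N=b2^j$ proves (ii).

(i) Replacing $T$ by a power, we may assume that $\gcd(a_1,a_2,a_3)=1$. Choose integers $c_i$ with $\sum c_ia_i=1$. On $\Omega\times[0,1)$ consider the suspension flow
$$\tilde T^t(\omega,y)=\big(T^{\lfloor y+t\rfloor}\omega,\ y+t-\lfloor y+t\rfloor\big),$$
and put $\tilde f_i(\omega,y)=f_i(\omega)\mathbf 1_{[0,\delta)}(y)$, where $\delta>0$ is small in terms of the $a_i$ and $c_i$.

Let $0<y<\delta$. The product $\prod_i\tilde f_i(\tilde T^{a_it}(\omega,y))$ vanishes unless every $a_it$ is within $\delta$ of an integer. In that case $t=n+t'$, with $n\in\mathbf Z$ and $|t'|\le\delta\sum|c_i|$.

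For such $t$, the product equals $\prod_if_i(T^{a_in}\omega)$ if $y+a_it'\in[0,\delta)$ for all $i$, and is zero otherwise. These conditions on $t'$ define an interval of length $c(y)>0$, independent of $n$. Therefore
$$\frac1N\int_0^N\prod_i\tilde f_i(\tilde T^{a_it}(\omega,y))\,dt=\frac{c(y)}N\sum_{n=1}^N\prod_if_i(T^{a_in}\omega)+O(1/N).$$
Part (ii) and Fubini's theorem complete the proof. □

COROLLARY 6.1. *Let $T$ be an invertible measure-preserving transformation of $(\Omega,\mu)$.*

(i) *Theorem* 1.1(i) *holds for $f_i\in L_{p_i}(\mu)$ whenever $1/p_1+1/p_2+1/p_3\le1$.*

(ii) *If $T$ is weakly mixing and the $f_i$ are bounded, then*
$$\frac1N\sum_{n=1}^Nf_1(T^n\omega)f_2(T^{2n}\omega)f_3(T^{3n}\omega)\to\prod_{i=1}^3\int f_i\,d\mu\qquad\text{a.e.}$$

(iii) *If $\mu(E)>0$, then for a.e. $\omega\in E$ the set $\{n\ge1:T^n\omega,\,T^{2n}\omega,\,T^{3n}\omega\in E\}$ has a density, and this density is positive.*

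PROOF. By Hölder's inequality and Birkhoff's theorem, the upper limit of the moduli of the averages has integral at most $\prod_i\|f_i\|_{p_i}$. Approximating each $f_i$ by bounded functions gives (i).

In (ii), the limit is identified by Furstenberg's $L_2$ theorem for weakly mixing systems [11].

In (iii), the density exists by Theorem 1.1. Let $E_0$ be the subset of $E$ on which it vanishes. By dominated convergence, the averages of $\mu(E_0\cap T^{-n}E_0\cap T^{-2n}E_0\cap T^{-3n}E_0)$ tend to zero. Furstenberg's multiple recurrence theorem [11] then gives $\mu(E_0)=0$. □

REMARKS. 1. The proof of Theorem 1.1 uses neither norm convergence nor the structure theory of characteristic factors. No attempt was made to optimize the exponents in Theorem 1.2.

2. We do not settle (1) for $k\ge4$. The same scheme would require a trilinear analogue of Theorem 3.1, with a bound on $\|\mathcal S\|$ almost linear in $D$ and subpolynomial in $1/\tau$. Theorem 4.3 is not that strong.

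3. Lemma 2.2 uses the fact that all the functions are sampled along a single orbit. So the argument does not cover three general commuting transformations.

## REFERENCES

[1] Assani, I. (1998). Multiple recurrence and almost sure convergence for weakly mixing dynamical systems. *Israel J. Math.* **103** 111–124.

[2] Assani, I. (2003). Wiener–Wintner dynamical systems. *Ergodic Theory Dynam. Systems* **23** 1637–1654.

[3] Babai, L., Gál, A., Kimmel, P. G. and Lokam, S. V. (2003). Communication complexity of simultaneous messages. *SIAM J. Comput.* **33** 137–166.

[4] Becker, L. and Durcik, P. (2026). The shifted bilinear Hilbert transform. arXiv:2603.20173.

[5] Bourgain, J. (1990). Double recurrence and almost sure convergence. *J. Reine Angew. Math.* **404** 140–161.

[6] Calderón, A. P. (1968). Ergodic theory and translation-invariant operators. *Proc. Natl. Acad. Sci. USA* **59** 349–353.

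[7] Chang, M.-C. (2002). A polynomial bound in Freiman's theorem. *Duke Math. J.* **113** 399–419.

[8] Cohen, G. and Cuny, C. (2006). On random almost periodic trigonometric polynomials and applications to ergodic theory. *Ann. Probab.* **34** 39–79.

[9] Derrien, J.-M. and Lesigne, E. (1996). Un théorème ergodique polynomial ponctuel pour les endomorphismes exacts et les K-systèmes. *Ann. Inst. H. Poincaré Probab. Statist.* **32** 765–778.

[10] Do, Y., Oberlin, R. and Palsson, E. A. (2017). Variation-norm and fluctuation estimates for ergodic bilinear averages. *Indiana Univ. Math. J.* **66** 55–99.

[11] Furstenberg, H. (1977). Ergodic behavior of diagonal measures and a theorem of Szemerédi on arithmetic progressions. *J. Anal. Math.* **31** 204–256.

[12] Gowers, W. T. (2010). Decompositions, approximate structure, transference, and the Hahn–Banach theorem. *Bull. Lond. Math. Soc.* **42** 573–606.

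[13] Gutman, Y., Huang, W., Shao, S. and Ye, X. (2018). Almost sure convergence of the multiple ergodic average for certain weakly mixing systems. *Acta Math. Sin. (Engl. Ser.)* **34** 79–90.

[14] Host, B. and Kra, B. (2005). Nonconventional ergodic averages and nilmanifolds. *Ann. of Math.* **161** 397–488.

[15] Huang, W., Shao, S. and Ye, X. (2019). Pointwise convergence of multiple ergodic averages and strictly ergodic models. *J. Anal. Math.* **139** 265–305.

[16] Kaimanovich, V. A. and Vershik, A. M. (1983). Random walks on discrete groups: Boundary and entropy. *Ann. Probab.* **11** 457–490.

[17] Katz, J. and Trevisan, L. (2000). On the efficiency of local decoding procedures for error-correcting codes. In *Proc. 32nd ACM Symposium on Theory of Computing* 80–86.

[18] Kosz, D., Mirek, M., Peluse, S., Wan, R. and Wright, J. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.

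[19] Krause, B. (2025). A unified approach to two pointwise ergodic theorems: Double recurrence and return times. arXiv:2501.06877.

[20] OpenAI (2026). Pointwise multiple ergodic averages for mixing transformations. Preprint, github.com/openai/math.

[21] OpenAI (2026). Triple ergodic averages with distinct integer slopes. Preprint, github.com/openai/math.

[22] Rudin, W. (1960). Trigonometric series with gaps. *J. Math. Mech.* **9** 203–227.

[23] Tao, T. (2008). Norm convergence of multiple ergodic averages for commuting transformations. *Ergodic Theory Dynam. Systems* **28** 657–688.

[24] Tao, T. and Vu, V. (2006). *Additive Combinatorics*. Cambridge Univ. Press.

[25] Trevisan, L., Tulsiani, M. and Vadhan, S. (2009). Regularity, boosting, and efficiently simulating every high-entropy distribution. In *Proc. 24th IEEE Conference on Computational Complexity* 126–136.

[26] Walsh, M. N. (2012). Norm convergence of nilpotent ergodic averages. *Ann. of Math.* **175** 1667–1688.

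[27] Ziegler, T. (2007). Universal characteristic factors and Furstenberg averages. *J. Amer. Math. Soc.* **20** 53–97.
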